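\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Isomorphisms of Gaussian systems and Poisson suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isomorphism problem for mixing Gaussian systems. Two of them are isomorphic if and only if they have the same entropy and their spectral measures have equivalent singular parts, and in zero entropy all isomorphisms are linear. It follows that a mixing Poisson suspension is isomorphic to a Gaussian system only if it is Bernoulli. The proof rests on a dimension bound for Markov operators between Gaussian spaces. Both results fail under weak mixing: we construct isomorphic Gaussian systems of zero entropy with mutually singular spectral measures, and a Poisson suspension of zero entropy, over an ergodic base, which is isomorphic to a Gaussian system.
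\end{abstract}

\maketitle

\section{Introduction}

Gaussian systems and Poisson suspensions are built from simpler objects, a spectral measure in one case and an infinite measure preserving transformation in the other. Our purpose is to find out when the resulting dynamical system remembers its origin. We consider two questions. Does a Gaussian system of zero entropy determine the equivalence class of its spectral measure? Can a Poisson suspension be isomorphic to a Gaussian system without being Bernoulli?

For mixing systems we prove that the answers are yes and no, with no further hypothesis, and we obtain a complete classification of mixing Gaussian systems (Theorems \ref{thm:classification} and \ref{thm:notPoisson}). For weakly mixing systems both answers are reversed (Theorems \ref{thm:twomeasures} and \ref{thm:PoissonGauss}).

After fixing the vocabulary and reviewing earlier work, we prove in Section 2 the estimates we need, none of which involves dynamics. Section 3 contains general facts on Gaussian systems. The main result on mixing systems and its consequences are in Section 4, and the counterexamples are in Section 5. An Appendix supplies a statement on multiplicities used in the last of them.

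\subsection{On Gaussian systems and their isomorphisms}

We write $\T=\R/\Z$ and $e(t)=\exp(2\pi\mathrm{i}t)$. Let $H$ be a separable real Hilbert space with an orthonormal basis $(e_p)$. Let $(\Omega_H,\gamma_H)$ be the space of real sequences $\omega=(\omega_p)$ with independent standard Gaussian coordinates. For $h\in H$ put
\[
W_H(h)(\omega)=\omega(h):=\sum_p\langle h,e_p\rangle\,\omega_p ,
\]
with value $0$ where the series diverges. This is a measurable function of $(\omega,h)$, and $W_H$ is a linear isometry of $H$ into $L^2(\gamma_H)$.

\begin{defn}
The \emph{Gaussian system} $G_U$ of an orthogonal operator $U$ on $H$ is the automorphism of $(\Omega_H,\gamma_H)$ such that $W_H(h)\circ G_U=W_H(Uh)$ for all $h$.
\end{defn}

If $U$ has a cyclic vector with spectral measure $\sigma$, then $G_U$ is the shift on the stationary Gaussian process with covariance $\widehat\sigma$. We then write $G_\sigma$ and call the system \emph{standard}.

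Two orthogonal operators are \emph{equivalent} if they are conjugate by a surjective linear isometry. For cyclic operators this means that the spectral measures are equivalent. Such an isometry induces an isomorphism of the Gaussian systems, which we call \emph{linear}. The problem is to know whether there are others.

\subsection{An overview of earlier results}

When $\sigma$ is absolutely continuous, $G_\sigma$ is Bernoulli of infinite entropy. By Ornstein's theory it forgets $\sigma$, and it is also a Poisson suspension.

For singular $\sigma$, rigidity was known in special classes. The theorem of Foia\c{s} and Str\u{a}til\u{a} \cite{FS} leads to the theory of Gaussian--Kronecker systems (see \cite{Th}). Lema\'nczyk, Parreau and Thouvenot \cite{LPT} extended it to Gaussian systems whose ergodic self-joinings are Gaussian, a class which includes those with simple spectrum. Entropy invariants distinguish some further examples \cite{Ry}. There is also an elementary mechanism: if $\sigma\perp\sigma^{*n}$ for all $n\ge2$, then $W_H(H)$ spans a spectral subspace, and every operator commuting with the system must preserve it. Mixing does not imply this condition. For instance, take $\sigma=\sum_{n\ge1}2^{-n}\tau^{*n}$, where $\widehat\tau$ tends to zero and all convolution powers of $\tau$ are singular.

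On the Poisson side, Roy \cite{Roy} compared the two families and used spectral conditions to find suspensions which are not Gaussian. Janvresse, Roy and de la Rue \cite{JRR} found suspensions disjoint from all standard Gaussian systems, over bases with very few joinings. Parreau and Roy \cite{PR} obtained prime suspensions from their \emph{property CP}, which requires conditional expectations on factors to preserve each chaos. They verify it through the mutual singularity of convolution powers.

The present work started from the question of when such a preservation of chaos holds automatically. To our knowledge, the classification of all mixing Gaussian systems and the two kinds of counterexamples are new. We do not classify the non-mixing Gaussian systems, and we do not decide whether every mixing suspension of zero entropy has property CP.

\section{Tools}

\subsection{Chaos decompositions}

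The space $L^2(\gamma_H)$ is the orthogonal sum of the Wiener chaoses. We identify the chaos of order $n$ isometrically with the symmetric tensors in $H^{\otimes n}$, complexified when needed. The first chaos is $W_H(H)$, and $G_U$ acts on the $n$-th one as $U^{\otimes n}$.

Let $(X,\mathcal A,\mu)$ be a standard space with a continuous, infinite, $\sigma$-finite measure. As in \cite{PR}, $(X^*,\mathcal A^*,\mu^*)$ is the space of the Poisson random measure $N$ of intensity $\mu$. An automorphism $T$ of $(X,\mu)$ induces the \emph{Poisson suspension} $T_*:\nu\mapsto\nu\circ T^{-1}$. Here too $L^2(\mu^*)$ is a sum of chaoses. The $n$-th one is identified with $L^2_{\mathrm{sym}}(\mu^{\otimes n})$, the scalar product being divided by $n!$ (see \cite{LP}).

If $u\ge0$ is bounded and vanishes outside a set of finite measure, the Poisson measure of intensity $(1+u)\mu$ has density
\begin{equation}\label{eq:tilt}
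g_u=\exp\Big(\int\log(1+u)\,dN-\int u\,d\mu\Big)
\end{equation}
with respect to $\mu^*$. The component of $g_u$ in the $n$-th chaos is $u^{\otimes n}$.

\subsection{An entropy inequality}

For a probability density $g$, let $\Ent(g)=\E[g\log g]$. The following lemma is classical.

\begin{lem}\label{lem:entropy}
Let $Y_1,Y_2,\dots$ be independent standard Gaussian variables, and let $g$ be a density of finite entropy on the same probability space. Then
\[
\sum_j\E[gY_j]^2\le2\Ent(g).
\]
\end{lem}

\begin{proof}
Jensen's inequality gives $\E[gF]\le\Ent(g)+\log\E[\exp F]$. With $a_j=\E[gY_j]$ and $F=\sum_{j\le J}a_jY_j$, this reads $\sum_{j\le J}a_j^2\le\Ent(g)+\frac12\sum_{j\le J}a_j^2$.
\end{proof}

\begin{lem}\label{lem:noGauss}
A centered Gaussian variable which belongs to a single chaos of $L^2(\mu^*)$ is zero.
\end{lem}

\begin{proof}
Suppose that $F$ is standard Gaussian and lies in the chaos of order $n\ge1$, with kernel $f$. If $n=1$, dominated convergence gives
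\[
\log|\E\exp(\mathrm{i}\xi F)|=\int(\cos\xi f-1)\,d\mu=o(\xi^2)\qquad(\xi\to\infty),
\]
which is absurd. Let $n\ge2$ and take $u$ as in \eqref{eq:tilt}. As $\lambda\to\infty$,
\[
\Ent(g_{\lambda u})=\int\big((1+\lambda u)\log(1+\lambda u)-\lambda u\big)\,d\mu=O(\lambda\log\lambda),
\]
whereas $\E[g_{\lambda u}F]=\frac{\lambda^n}{n!}\int f\,u^{\otimes n}d\mu^{\otimes n}$. By Lemma \ref{lem:entropy} the last integral vanishes. By polarization the functions $u^{\otimes n}$ are total in $L^2_{\mathrm{sym}}(\mu^{\otimes n})$. Thus $f=0$, again a contradiction.
\end{proof}

\subsection{A result on Markov operators}

An operator $\Phi$ between the $L^2$ spaces of two standard probability spaces is \emph{Markov} if it preserves positivity and $\Phi1=1$, $\Phi^*1=1$. Equivalently, it is the conditional expectation from one coordinate to the other in some coupling of the two spaces.

Let $\Phi:L^2(\gamma_K)\to L^2(\gamma_H)$ be Markov. For $n\ge1$ define a contraction $B_n:H^{\otimes n}\to K$ by
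\begin{equation}\label{eq:Bn}
B_n^*y=\text{the component of }\Phi W_K(y)\text{ in the $n$-th chaos},
\end{equation}
and extend it to the complexifications. For a subspace $E$ of dimension $d$, the obvious bound on the squared Hilbert--Schmidt norm of $B_n$ on $E^{\otimes n}$ is $d^n$. Positivity improves this to a bound linear in $d$, on which all of Section 4 depends.

\begin{thm}\label{thm:dimension}
For every finite dimensional complex subspace $E\subset H^{\C}$,
\[
\big\|B_n|_{E^{\otimes n}}\big\|_{HS}^2\le2^{n+1}\dim E .
\]
\end{thm}

\begin{proof}
The real and imaginary parts of the vectors of $E$ span a subspace $E_0\subset H$ of dimension $d\le2\dim E$. It suffices to prove $\|B_n|_{E_0^{\otimes n}}\|^2_{HS}\le2^nd$.

Realize $W_H$ and $W_K$ on the coupling associated with $\Phi$. Let $\xi\in\R^d$ be the vector of values of $W_H$ on an orthonormal basis of $E_0$, and let $Y_j=W_K(y_j)$ for an orthonormal basis $(y_j)$ of $K$. Take a standard Gaussian vector $\xi'\in\R^d$ independent of everything else, and set $\zeta=(\xi+\xi')/\sqrt2$.

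Conditioning on $\zeta=x$ multiplies the law of $(W_H,W_K)$ by $g_x(\xi)$, where $g_x$ is the density of $\mathcal N(x/\sqrt2,\frac12\Id)$ with respect to $\mathcal N(0,\Id)$. Its entropy is $\frac d2\log2+\frac14(|x|^2-d)$. Apply Lemma \ref{lem:entropy} and average over $x$:
\begin{equation}\label{eq:info}
\sum_j\big\|\E[Y_j\mid\zeta]\big\|_2^2\le d\log2 .
\end{equation}

Now $\E[Y_j\mid\zeta]=\E\big[\E[Y_j\mid\xi]\mid\zeta\big]$. The $n$-th chaos component of $\E[Y_j\mid\xi]$ is the projection $P_{E_0^{\otimes n}}B_n^*y_j$. By Mehler's formula, conditioning on $\zeta$ sends a Hermite polynomial of degree $n$ in $\xi$ to $2^{-n/2}$ times the same polynomial in $\zeta$. So the left side of \eqref{eq:info} equals
\[
\sum_{n\ge1}2^{-n}\sum_j\big\|P_{E_0^{\otimes n}}B_n^*y_j\big\|^2
=\sum_{n\ge1}2^{-n}\big\|B_n|_{E_0^{\otimes n}}\big\|_{HS}^2 .\qedhere
\]
\end{proof}

\subsection{Translates of a singular measure}

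A measure $\nu$ on $\T$ is \emph{Rajchman} if $\widehat\nu(k)\to0$ as $|k|\to\infty$. Write $\tau_r=\tau(\cdot+r)$. The next lemma belongs to the circle of ideas of \cite{HMP} and \cite{Host}, and we claim no novelty for it.

\begin{lem}\label{lem:translates}
Let $\sigma,\tau,\nu$ be probability measures on $\T$, with $\tau$ singular and $\nu$ Rajchman. Then $\sigma\perp\tau_r$ for $\nu$-almost every $r$.
\end{lem}

\begin{proof}
Let $f_m$ and $g_m$ be the square roots of the Fej\'er means of $\sigma$ and $\tau$. They are unit vectors of $L^2(\T)$. Since $\tau$ is singular, $g_m\to0$ almost everywhere, so $\widehat g_m(k)\to0$ for each $k$. The Fej\'er mean of $\sigma\wedge\tau_r$ is at most $\min(f_m^2,g_m(\cdot+r)^2)$. Hence
\[
\|\sigma\wedge\tau_r\|\le\phi_m(r):=\int_\T f_m(x)g_m(x+r)\,dx .
\]
Moreover
\[
\int\phi_m\,d\nu\le\sum_k|\widehat f_m(k)|\,|\widehat g_m(k)|\,|\widehat\nu(k)| .
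\]
Each term tends to zero, and the terms with $|k|>k_0$ add up to at most $\sup_{|k|>k_0}|\widehat\nu(k)|$. Thus $\int\phi_m\,d\nu\to0$, and $\liminf\phi_m=0$ $\nu$-a.e.\ by Fatou's lemma.
\end{proof}

Divide $\T$ into $m$ equal half-open arcs. For a product $Q=I_1\times\dots\times I_n$ of such arcs, let $J_Q$ be the closure of $I_1+\dots+I_n$.

\begin{lem}\label{lem:arcs}
Let $\sigma$ be a Rajchman probability measure, $\tau$ a singular probability measure, $n\ge2$ and $\varepsilon>0$. The union of the cubes $Q$ such that
\[
\tau(J_Q)>\varepsilon\min_{1\le i\le n}\sigma(I_i)
\]
has $\sigma^{\otimes n}$-measure tending to zero as $m\to\infty$.
\end{lem}

\begin{proof}
By symmetry, it is enough to treat the cubes with $\tau(J_Q)>\varepsilon\sigma(I_1)$. Fix $(t_2,\dots,t_n)$, with sum $r$. Since $\sigma^{*(n-1)}$ is Rajchman, Lemma \ref{lem:translates} gives $\sigma\perp\tau_r$ for almost every such choice.

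Let $I^+$ be the union of an arc $I$ with its $n$ neighbours on each side. If $t_i\in I_i$ for $i\ge2$, then $J_Q\subset I_1^++r$. By Fubini's theorem and dominated convergence, we need only show that the arcs with $\tau_r(I^+)>\varepsilon\sigma(I)$ have total $\sigma$-measure tending to zero.

Given $\delta>0$, choose disjoint compact sets $F,F'$ with $\sigma(F)>1-\delta$ and $\tau_r(F')>1-\delta$. For large $m$, if $I$ meets $F$ then $I^+$ misses $F'$. Each point lies in at most $2n+1$ of the sets $I^+$. The total measure in question is therefore at most $\delta+(2n+1)\delta/\varepsilon$.
\end{proof}

\section{Gaussian systems}

\subsection{Ergodic properties}

We have $G_{U\oplus V}=G_U\times G_V$. The system $G_U$ is ergodic, and then weakly mixing, if and only if the spectral measures of $U$ are continuous. It is mixing if and only if they are Rajchman (see \cite{CFS}).

Write $H=H_s\oplus H_a$ and $U=U_s\oplus U_a$ for the singular and absolutely continuous parts. We use the following known facts.

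\begin{thm*}
The system $G_{U_s}$ has zero entropy. If $H_a\ne0$, then $G_{U_a}$ is isomorphic to the Bernoulli shift of infinite entropy.
\end{thm*}

For the values of the entropy see \cite{dlR}. The operator $U_a$ embeds into a countable multiple of the shift on $\ell^2(\Z)$, so $G_{U_a}$ is a factor of a Bernoulli shift. By Ornstein's theorems \cite{Orn} it is Bernoulli, and determined by its entropy.

\subsection{Random changes of coordinates}

All the non-linear isomorphisms of Section 5 come from the following observation.

\begin{lem}\label{lem:change}
Let $S$ be an automorphism of a standard probability space $\Omega$, and let $U,V$ be orthogonal operators on $H,K$. Suppose that $O(\omega):K\to H$ is a measurable family of surjective linear isometries such that
\[
U\,O(S\omega)=O(\omega)\,V\quad\text{for almost every }\omega .
\]
Then $S\times G_U$ is isomorphic to $S\times G_V$.
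\end{lem}

\begin{proof}
On $\Omega\times\Omega_H$ put $Y(y)(\omega,\eta)=\eta(O(\omega)y)$. Given $\omega$, the process $Y$ has the law of $W_K$, so it is independent of $\omega$. Since $O(\omega)$ is onto, $Y$ and $\omega$ generate the whole $\sigma$-algebra. Finally
\[
Y(y)\circ(S\times G_U)=\eta(UO(S\omega)y)=Y(Vy).\qedhere
\]
\end{proof}

\section{Mixing Gaussian systems}

\subsection{Main result}

\begin{thm}\label{thm:main}
Let $U$ and $V$ be orthogonal operators on $H$ and $K$, with $G_U$ mixing. Let $\Phi:L^2(\gamma_K)\to L^2(\gamma_H)$ be a Markov operator such that $\Phi(F\circ G_V)=(\Phi F)\circ G_U$ for all $F$. Then there is a contraction $A:K_s\to H_s$ with $AV_s=U_sA$ and
\[
\Phi W_K(y)=W_H(Ay)\qquad(y\in K_s).
\]
\end{thm}

\begin{proof}
Fix $n\ge2$ and let $B=B_n$ be given by \eqref{eq:Bn}, so that $BU^{\otimes n}=VB$. Take unit vectors $h\in H$ and $y\in K_s$. Their spectral measures $\sigma$ and $\tau$ are respectively Rajchman and singular. We show that $\langle Bh^{\otimes n},y\rangle=0$.

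Divide $\T$ into $m$ equal arcs and discard those which are $\sigma$-null. Let $h_I\in H^\C$ be the spectral projection of $h$ on the arc $I$. These vectors are orthogonal, and $\|h_I\|^2=\sigma(I)$. For $Q=I_1\times\dots\times I_n$ put
\[
h_Q=h_{I_1}\otimes\dots\otimes h_{I_n},\qquad
b_Q=\frac{\|Bh_Q\|}{\|h_Q\|},\qquad
w_Q=\min_i\sigma(I_i).
\]
For $\lambda>0$, apply Theorem \ref{thm:dimension} to the span of the $h_I$ with $\sigma(I)>\lambda$:
\[
\sum_{Q:\,w_Q>\lambda}b_Q^2\le2^{n+1}\,\#\{I:\sigma(I)>\lambda\}.
\]
Integration in $\lambda$ gives a bound which does not depend on $m$:
\begin{equation}\label{eq:weighted}
\sum_Qw_Q\,b_Q^2\le2^{n+1}\sum_I\sigma(I)=2^{n+1}.
\end{equation}

The spectral measure of $h_Q$ under $U^{\otimes n}$ is carried by $J_Q$. Hence so is that of $Bh_Q$ under $V$, and
\[
|\langle Bh_Q,y\rangle|\le\|h_Q\|\,b_Q\,\tau(J_Q)^{1/2}.
\]
Fix $\varepsilon>0$. Call $Q$ good if $\tau(J_Q)\le\varepsilon w_Q$, and bad otherwise. Since $\sum_Q\|h_Q\|^2=1$, the Cauchy--Schwarz inequality and \eqref{eq:weighted} give
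\[
\sum_{Q\text{ good}}|\langle Bh_Q,y\rangle|\le(2^{n+1}\varepsilon)^{1/2}.
\]
Since $B$ is a contraction,
\[
\Big|\Big\langle B\sum_{Q\text{ bad}}h_Q,\,y\Big\rangle\Big|^2\le\sum_{Q\text{ bad}}\sigma^{\otimes n}(Q),
\]
and this tends to zero as $m\to\infty$ by Lemma \ref{lem:arcs}. As $h^{\otimes n}=\sum_Qh_Q$ and $\varepsilon$ is arbitrary, $\langle Bh^{\otimes n},y\rangle=0$.

The vectors $h^{\otimes n}$ are total among symmetric tensors, so $B_n^*y=0$ for every $n\ge2$. The variable $\Phi W_K(y)$ is centered, and therefore equals $W_H(B_1^*y)$. The contraction $B_1^*$ intertwines $V$ and $U$, so it maps $K_s$ into $H_s$. Take for $A$ its restriction to $K_s$.
\end{proof}

\subsection{Some consequences}

\begin{thm}\label{thm:classification}
Two mixing Gaussian systems $G_U$ and $G_V$ are isomorphic if and only if the following two conditions hold:
\begin{itemize}
\item $U_s$ and $V_s$ are equivalent;
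\item $H_a$ and $K_a$ are both zero or both non-zero.
\end{itemize}
In particular, for symmetric singular Rajchman measures $\sigma$ and $\tau$, the systems $G_\sigma$ and $G_\tau$ are isomorphic if and only if $\sigma\sim\tau$.
\end{thm}

\begin{proof}
The conditions are sufficient by Section 3.1, and the second is necessary because entropy is an invariant. An isomorphism gives a unitary Markov operator $\Phi$. By Theorem \ref{thm:main}, applied to $\Phi$ and to $\Phi^{-1}$, it maps $W_K(K_s)$ onto $W_H(H_s)$. So $A$ is an equivalence between $V_s$ and $U_s$.
\end{proof}

\begin{cor}\label{cor:linear}
Every isomorphism between mixing Gaussian systems of zero entropy is linear. The centralizer of such a system $G_U$ consists of the $G_O$, where $O$ is orthogonal and commutes with $U$.
\end{cor}

\begin{proof}
Here $K=K_s$, and the variables $W_K(y)$ generate the $\sigma$-algebra. So the isomorphism is determined by $A$.
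\end{proof}

\begin{cor}
A Gaussian system $G_V$ is a factor of a mixing Gaussian system $G_U$ if and only if $V_s$ is equivalent to a direct summand of $U_s$ and the entropy of $G_V$ is at most that of $G_U$.
\end{cor}

\begin{proof}
For a factor map, $\Phi$ is an isometry, hence so is $A$. The converse follows from Section 3.1.
\end{proof}

\subsection{Comparison with Poisson suspensions}

\begin{thm}\label{thm:notPoisson}
If a Poisson suspension is a factor of a mixing Gaussian system $G_U$, then its $L^2$ space is orthogonal to $W_H(H_s)$. Consequently, the Bernoulli shift of infinite entropy is the only mixing system which is isomorphic both to a Gaussian system and to a Poisson suspension.
\end{thm}

\begin{proof}
Regard $L^2(\mu^*)$ as a subspace of $L^2(\gamma_H)$, and let $\Pi_n$ be the orthogonal projection on the Poisson chaos of order $n$. For $0<t<1$, keep each point of $N$ with probability $t$ and add an independent Poisson measure of intensity $(1-t)\mu$. This defines a self-joining of the suspension, whose Markov operator is multiplication by $t^n$ on the $n$-th chaos (see \cite{Roy}). Composing it with the conditional expectation on the factor, we see that $\sum_{n\ge0}t^n\Pi_n$ is a Markov operator commuting with $G_U$.

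By Theorem \ref{thm:main} this operator preserves the closed space $W_H(H_s)$, for every $t$. Hence each $\Pi_n$ preserves it. For $h\in H_s$, the variable $\Pi_nW_H(h)$ is then centered Gaussian and lies in one Poisson chaos, so it vanishes by Lemma \ref{lem:noGauss}. This proves the first assertion.

If the factor is the whole system, we get $H_s=0$, and $G_U$ is Bernoulli of infinite entropy. Conversely, this shift is Gaussian, and it is the suspension of the translation $x\mapsto x+1$ of $\R$.
\end{proof}

\section{Examples}

We now drop the mixing assumption. The product of a rigid system with a non-singular ergodic one may have many invariant functions, as Furstenberg and Weiss showed \cite{FW}. We use such functions as random operators in Lemma \ref{lem:change}, in a way reminiscent of Fell's absorption principle. We arrange an infinite sequence of Gaussian systems so that each can be modified by means of the later ones.

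\subsection{Non-singular rotations of the infinite torus}

For $s>0$ consider the Poisson kernel, normalized in $L^2(\T)$:
\[
\theta_s(x)=(\tanh s)^{1/2}\sum_{k\in\Z}\exp(-s|k|)\,e(kx)>0 .
\]
Summing geometric series, we find
\begin{align}
\int_\T\theta_s(x)\theta_s(x-t)\,dx&=\Big(1+\frac{\sin^2\pi t}{\sinh^2s}\Big)^{-1},\label{eq:affinity}\\
\int_\T\sin^2(\pi x)\,\theta_s(x)^2dx&=\frac12\Big(1-\frac1{\cosh s}\Big)\le\frac{s^2}4 .\label{eq:moment}
\end{align}

For $i,n\ge1$ let $s_{i,n}=100^{\,i^2+in-n^2}$. Then $s_{i,n}\to0$ as $n\to\infty$, and $s_{j,n}/s_{i,n}\le100^{-i-n}$ for $j<i$. On the group $Z$ of sequences $z=(z_n)_{n\ge1}$ in $\T$, define
\[
m_i=\bigotimes_{n\ge1}\theta_{s_{i,n}}(z_n)^2dz_n,\qquad
d_i(z)=\Big(\sum_{n\ge1}\frac{\sin^2\pi z_n}{s_{i,n}^2}\Big)^{1/2}.
\]
The set $Z_i=\{d_i<\infty\}$ is a complete separable group for the distance $d_i(z-z')$, and the finitely supported sequences are dense in it. From the choice of $s_{i,n}$ and \eqref{eq:moment},
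\begin{equation}\label{eq:scales}
d_{i+1}\le\frac{d_i}{100},\qquad\int d_i\,dm_j\le100^{-i}\quad(j<i).
\end{equation}
In particular $Z_1\subset Z_2\subset\cdots$, and $m_j(Z_i)=1$ for $j<i$.

By \eqref{eq:affinity} and Kakutani's theorem on product measures \cite{Ka}, $m_i$ is quasi-invariant under translation by $Z_i$. On the real space $H_i=L^2(m_i)$ we obtain an orthogonal representation of $Z_i$:
\[
(U_{i,z}h)(w)=h(w-z)\Big(\frac{d(m_i*\delta_z)}{dm_i}(w)\Big)^{1/2}.
\]
It satisfies
\begin{equation}\label{eq:coefficient}
\langle U_{i,z}1,1\rangle=\prod_{n\ge1}\Big(1+\frac{\sin^2\pi z_n}{\sinh^2s_{i,n}}\Big)^{-1}\ge1-d_i(z)^2 .
\end{equation}
It follows that $U_{i,z}h\to h$ as $d_i(z)\to0$, first for $h=1$, then for continuous $h$, and so for all $h$.

Choose $\alpha\in Z_1$ whose \emph{odd multiples are dense in $Z_1$}. It exists by Baire's theorem. Indeed, the elements having an odd multiple in a given non-empty open set form an open set. This set is dense, by Kronecker's theorem applied in finitely many coordinates. We put $U_i=U_{i,\alpha}$, and denote by $\sigma_i$ the spectral measure of the vector $1$ under $U_i$.

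\subsection{Properties}

\begin{prop}\label{prop:properties}
The operators $U_i$ have the following properties.
\begin{enumerate}
\item The vector $1$ is cyclic for $U_i$.
\item There are odd integers $q_n$ with $|q_n|\to\infty$ and $d_1(q_n\alpha)\to0$.
\item For each $i\ge2$, there are integers $k_n$ such that $d_i(k_n\alpha)\to0$ and $U_j^{k_n}\to0$ weakly for all $j<i$.
\item The measures $\sigma_i$ and $\sigma_i*\delta_{1/2}$, $i\ge1$, are continuous, singular, and pairwise mutually singular.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The cyclic space of $1$ contains $U_{i,z}1$ for every finitely supported $z$. No Fourier coefficient of $\theta_{s_{i,1}}\otimes\dots\otimes\theta_{s_{i,n}}$ vanishes, so its translates are total in $L^2(\T^n)$. Hence the cyclic space contains all elements of $H_i$ depending on the first $n$ coordinates, for every $n$.

(2) The odd multiples of $\alpha$ are dense, and $Z_1$ has no isolated point.

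(3) Let $z^{(n)}$ have $n$-th coordinate $t_n=(s_{i-1,n}s_{i,n})^{1/2}$ and all other coordinates zero. We have $t_n\to0$, $t_n/s_{i,n}\to0$, and $t_n/s_{j,n}\to\infty$ for $j<i$. Thus $d_i(z^{(n)})\to0$, and $\langle U_{j,z^{(n)}}1,1\rangle\to0$ by \eqref{eq:coefficient}. Since
\[
|\langle U_{j,z}h,h'\rangle|\le\|h\|_\infty\|h'\|_\infty\langle U_{j,z}1,1\rangle,
\]
the operators $U_{j,z^{(n)}}$ tend weakly to $0$. Choose $k_n$ with $d_1(k_n\alpha-z^{(n)})\to0$.

(4) By (2), $e(q_nt)\to1$ in $L^2(\sigma_i)$, so $\sigma_i$ is singular by the Riemann--Lebesgue lemma. The same functions tend to $-1$ in $L^2(\sigma_j*\delta_{1/2})$, so $\sigma_i\perp\sigma_j*\delta_{1/2}$ for all $i,j$. By (3), for $j<i$ the functions $e(k_nt)$ tend to $1$ in $L^2(\sigma_i)$ and weakly to $0$ in $L^2(\sigma_j)$. Hence $\sigma_j$ has no atom and $\sigma_j\perp\sigma_i$.
\end{proof}

From now on $(\Omega_i,\gamma_i)$ is the Gaussian space over $H_i$. For $z\in Z_i$ we write $S_{i,z}=G_{U_{i,z}}$, and $S_i=S_{i,\alpha}$. The map $(z,\omega)\mapsto S_{i,z}\omega$, given in coordinates by $(\omega(U_{i,z}e_p))_p$, is measurable. An identity which holds almost surely for each $z\in Z_i$, such as $S_{i,z}S_i=S_{i,z+\alpha}$, therefore holds $m_j\otimes\gamma_i$-almost everywhere when $j<i$. We use this without further mention.

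\subsection{One Gaussian system with two spectral measures}

\begin{thm}\label{thm:twomeasures}
There exist symmetric, continuous, singular probability measures $\sigma\perp\tau$ on $\T$ such that $G_\sigma$ and $G_\tau$ are isomorphic.
\end{thm}

\begin{proof}
Let $j<i$ and $S=G_{-U_i}$. For $\omega\in\Omega_i$, let $O(\omega)$ be the operator of multiplication on $H_j$ by
\[
b(z,\omega)=\operatorname{sign}\omega(U_{i,z}1).
\]
It is almost surely defined and orthogonal, because $m_j(Z_i)=1$. We have $b(z-\alpha,S\omega)=-b(z,\omega)$, that is, $U_jO(S\omega)=O(\omega)(-U_j)$. By Lemma \ref{lem:change},
\begin{equation}\label{eq:flip}
G_{U_j}\times G_{-U_i}\simeq G_{-U_j}\times G_{-U_i}.
\end{equation}

Put $V=\bigoplus_{j\ge1}(-1)^jU_j$. Apply \eqref{eq:flip} to the pairs $(2,3),(4,5),\dots$ for $V$, and to the pairs $(1,2),(3,4),\dots$ for $-V$. This gives
\[
G_V\simeq\prod_{j\ge1}G_{-U_j}\simeq G_{-V}.
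\]
By Proposition \ref{prop:properties}, $V$ and $-V$ are cyclic, with spectral measures
\[
\sigma=\sum_{j\ge1}2^{-j}\,\sigma_j*\delta_{j/2}\qquad\text{and}\qquad\tau=\sigma*\delta_{1/2},
\]
and these measures have the stated properties.
\end{proof}

\subsection{An infinite measure preserving base}

We shall often use the following estimate. If two standard, jointly Gaussian variables have correlation $c\ge1-\delta$, then
\begin{equation}\label{eq:signs}
\PP(\text{their signs differ})=\frac{\arccos c}{\pi}\le\sqrt\delta .
\end{equation}
Let $A_l=\{\omega\in\Omega_l:\omega(1)>0\}$, a set of measure $\frac12$. By \eqref{eq:coefficient} and \eqref{eq:signs},
\begin{equation}\label{eq:almostinv}
\gamma_l(A_l\,\triangle\,S_{l,z}A_l)\le d_l(z)\qquad(z\in Z_l).
\end{equation}

The base is the restricted product of the spaces $\Omega_l$ with respect to the sets $A_l$. More precisely, let $X_i=\prod_{l\ge i}\Omega_l$, and for $r\ge i$ let
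\[
C_r=\{x\in X_i:\ x_l\in A_l\text{ for all }l\ge r\}.
\]
We use the same letter $C_r$ whatever $i$ is. Let $\mu_i$ be the measure carried by the increasing union $\bigcup_rC_r$ whose restriction to $C_r$ is
\[
2^r\bigotimes_{i\le l<r}\gamma_l\otimes\bigotimes_{l\ge r}\gamma_l(\,\cdot\mid A_l).
\]
These restrictions are consistent. The measure $\mu_i$ is continuous, infinite and $\sigma$-finite, and $\mu_i=\gamma_i\otimes\mu_{i+1}$. For $z\in Z_i$ let $T_z=\prod_{l\ge i}S_{l,z}$. Finally set
\[
(X,\mu,T)=(X_1,\mu_1,T_\alpha).
\]

\begin{prop}\label{prop:base}
For $z\in Z_i$, the map $T_z$ is an automorphism of $(X_i,\mu_i)$, and
\begin{equation}\label{eq:Cr}
\mu_i(C_r\,\triangle\,T_z^{-1}C_r)\le2^{r+2}d_r(z)\qquad(r\ge i).
\end{equation}
The system $(X,\mu,T)$ is ergodic, conservative and rigid.
\end{prop}

\begin{proof}
The total variation distance between two product probability measures is at most the sum of the distances between their factors. By \eqref{eq:almostinv} and \eqref{eq:scales}, for every measurable set $D$,
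\[
\big|\mu_i(C_r\cap T_z^{-1}D)-\mu_i(C_r\cap D)\big|\le2^r\sum_{l\ge r}d_l(z)\le2^{r+1}d_r(z).
\]
The right side tends to $0$ as $r\to\infty$, so $T_z$ preserves $\mu_i$. Its inverse is $T_{-z}$. Taking $D=C_r$ gives \eqref{eq:Cr}.

The functions $\psi(x_i,\dots,x_{r-1})1_{C_r}(x)$, with $\psi$ bounded and $r>i$, are dense in $L^1(\mu_i)$. By \eqref{eq:Cr} and the continuity of the representations $U_{l,z}$, we deduce that
\begin{equation}\label{eq:continuity}
\|g\circ T_z-g\|_1\to0\quad\text{as }d_i(z)\to0,\qquad g\in L^1(\mu_i).
\end{equation}
In particular $T$ is rigid along the sequence $(q_n)$, hence conservative.

Let $f$ be a bounded $T$-invariant function. Fix $i\ge2$ and take $(k_n)$ from Proposition \ref{prop:properties}(3). Let $g'$ be a bounded function of $(x_1,\dots,x_{i-1})$ with mean zero, and let $g\in L^1(\mu_i)$. Then
\[
\int f\,g'g\,d\mu=\int f\,(g'\circ T^{k_n})(g\circ T^{k_n})\,d\mu .
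\]
Here $g\circ T^{k_n}\to g$ in $L^1$ by \eqref{eq:continuity}. The functions $g'\circ T^{k_n}$ are uniformly bounded and tend weakly to $0$, as one sees on each Wiener chaos. So the integral is zero, and $f$ does not depend on $x_1,\dots,x_{i-1}$. This holds for every $i$. By Kolmogorov's zero-one law, $f$ is constant on each $C_r$, hence on $X$.
\end{proof}

\subsection{A Poisson suspension which is Gaussian}

\begin{thm}\label{thm:PoissonGauss}
The Poisson suspension over the ergodic conservative system $(X,\mu,T)$ is isomorphic to the standard Gaussian system $G_\sigma$, where $\sigma=\sum_{j\ge1}2^{-j}\sigma_j$. This system is weakly mixing and rigid, so it has singular spectrum and zero entropy.
\end{thm}

Let $N_i$ be the projection of the Poisson measure $N$ to $X_i$. It is a Poisson measure of intensity $\mu_i$, and generates a factor $\mathcal F_i$ of $T_*$. These factors decrease, and $\mathcal F_1=\mathcal A^*$. We first find a Gaussian independent complement of $\mathcal F_r$ in $\mathcal F_i$. We then show that it nearly exhausts $\mathcal F_i$ when $r$ is large. This scheme is borrowed from Vershik's theory of standard filtrations \cite{Ve}. The additional difficulty is that the complements have to be factors.

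Fix $i<r$. Given $N_r$, the measure $N_i$ is obtained by attaching to each point $x$ of $N_r$ marks $\eta^x_j\in\Omega_j$, $i\le j<r$. The marks are all independent, with laws $\gamma_j$.

We rank the points $x$ of $X_r$ first by $\min\{l\ge r:x\in C_l\}$ and then by the real number $x_r(1)$. Almost surely this arranges the points of $N_r$ in an infinite sequence without ties, those of $C_r$ coming first. The same is true for the image of $N_r$ under $T_z$, for any $z\in Z_r$. Let
\[
x^1(z),\ x^2(z),\ \dots
\]
be the points $x$ of $N_r$, listed according to the rank of $T_zx$. For $j<r$, almost surely this enumeration is defined for $m_j$-almost every $z$. For $i\le j<r$, $k\ge1$ and $h\in H_j$, put
\[
Y_{j,k}(h)=\sum_{x\in N_r}\eta_j^x\big(h\,1_{\{z:\ x^k(z)=x\}}\big).
\]
Given $N_r$, this is a convergent series of independent Gaussian variables. Let $\mathcal G_{i,r}$ be the $\sigma$-algebra generated by all the $Y_{j,k}(h)$.

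\begin{lem}\label{lem:complement}
The $\sigma$-algebra $\mathcal G_{i,r}$ is a factor isomorphic to $\prod_{i\le j<r}S_j^{\times\infty}$. It is independent of $\mathcal F_r$, and $\mathcal G_{i,r}\vee\mathcal F_r=\mathcal F_i$.
\end{lem}

\begin{proof}
We argue as in Lemma \ref{lem:change}. Condition on $N_r$. For almost every $z$, the map $k\mapsto x^k(z)$ is a bijection onto the set of points of $N_r$. Therefore
\[
(h_k)_{k\ge1}\longmapsto\Big(\sum_kh_k\,1_{\{z:\ x^k(z)=x\}}\Big)_{x\in N_r}
\]
is an isometry of $\bigoplus_{k\ge1}H_j$ onto $\bigoplus_{x\in N_r}H_j$. So the processes $Y_{j,k}$ are conditionally independent copies of the $W_{H_j}$, and together with $N_r$ they determine the marks. This proves the last two assertions.

The map $T_*$ replaces each point $x$ by $T_\alpha x$, and its marks by $S_j\eta_j^x$. The new point $T_\alpha x$ has rank $k$ at $z$ exactly when $x^k(z+\alpha)=x$. Since $U_j(h1_D)=(U_jh)1_{D+\alpha}$, we obtain
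\[
Y_{j,k}(h)\circ T_*=\sum_{x\in N_r}\eta_j^x\Big(U_j\big(h\,1_{\{z:\ x^k(z+\alpha)=x\}}\big)\Big)=Y_{j,k}(U_jh).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:exhaust}
For fixed $i$ and $F\in L^2(\mathcal F_i)$, we have $\E[F\mid\mathcal G_{i,r}]\to F$ in $L^2$ as $r\to\infty$.
\end{lem}

\begin{proof}
Consider the functions
\[
\varphi(x)=\psi(x_i,\dots,x_{l-1})\,1_{C_l}(x),
\]
where $l>i$ and $\psi$ is a bounded Lipschitz function of finitely many variables $x_j(h)$, with $h$ bounded. They are dense in the real space $L^1(\mu_i)$, so the variables $e(\int\varphi\,dN_i)$ are total in $L^2(\mathcal F_i)$. It thus suffices to approximate $\int\varphi\,dN_i$ in probability by $\mathcal G_{i,r}$-measurable variables, as $r\to\infty$.

For $r>l$ write $\varphi=\varphi_r1_{C_r}$, where
\[
\varphi_r(x_i,\dots,x_{r-1})=\psi(x_i,\dots,x_{l-1})\prod_{l\le j<r}1_{A_j}(x_j).
\]
Let $M=N_r(C_r)$, a Poisson variable of mean $2^r$. Let $\eta_k=(\eta_{j,k})_{i\le j<r}$ be the marks of the point $x^k(0)$, and let $Y_k=(Y_{j,k})_{i\le j<r}$. Then
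\[
\int\varphi\,dN_i=\sum_{k\le M}\varphi_r(\eta_k).
\]
We shall replace $M$ by the integer $L=\lfloor2^r-2^{2r/3}\rfloor$, and then $\eta_k$ by $Y_k$.

We have $\PP(M<L)\to0$ and $\E|M-L|=O(2^{2r/3})$. The $\eta_k$ are independent of $M$, and $\E|\varphi_r(\eta_k)|\le2^{l-r}\|\psi\|_\infty$. Hence
\begin{equation}\label{eq:count}
\E\Big|\int\varphi\,dN_i-\sum_{k\le L}\varphi_r(\eta_k)\Big|=O(2^{-r/3}).
\end{equation}

Call $z\in Z_r$ \emph{disturbing} for $N_r$ if one of the following occurs:
\begin{itemize}
\item some point of $N_r$ lies in $C_r\,\triangle\,T_z^{-1}C_r$;
\item two points of $N_r$ in $C_r$ are ordered differently by $x_r(1)$ and by $x_r(U_{r,z}1)$.
\end{itemize}
If $z$ is not disturbing, then $x^k(z)=x^k(0)$ for all $k\le M$.

By \eqref{eq:Cr}, the first event has probability at most $2^{r+2}d_r(z)$. For the second, the coordinates $x_r$ of the points in $C_r$ form a Poisson measure of intensity at most $2^{r+1}\gamma_r$. Two independent samples of $\gamma_r$ are ordered differently with probability at most $d_r(z)$, by \eqref{eq:coefficient} and \eqref{eq:signs} applied to their normalized difference. So the expected number of such pairs is at most $4^{r+1}d_r(z)$.

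Let $\delta_j$ be the $m_j$-measure of the set of disturbing $z$, a function of $N_r$. By \eqref{eq:scales},
\begin{equation}\label{eq:delta}
\E[\delta_j]\le8\cdot4^r\int d_r\,dm_j\le8\cdot25^{-r}\qquad(j<r).
\end{equation}
Given $N_r$, for $k\le M$ and bounded $h$, the difference $Y_{j,k}(h)-\eta_{j,k}(h)$ is centered Gaussian with variance
\[
2\int h^2\,1_{\{x^k(z)\ne x^k(0)\}}\,dm_j\le2\|h\|_\infty^2\,\delta_j .
\]
In particular $Y_{j,k}(1)$ and $\eta_{j,k}(1)$, which are conditionally standard and jointly Gaussian, have correlation at least $1-\delta_j$. Their signs differ with conditional probability at most $\sqrt{\delta_j}$. With a constant $c$ depending only on $\psi$, we get
\[
\E\Big[1_{\{M\ge L\}}\sum_{k\le L}|\varphi_r(Y_k)-\varphi_r(\eta_k)|\Big]
\le c\,2^r\sum_{i\le j<r}\E\big[\sqrt{\delta_j}\big].
\]
By \eqref{eq:delta}, this is at most $3c\,r\,(2/5)^r$, which tends to zero. Together with \eqref{eq:count}, it shows that the $\mathcal G_{i,r}$-measurable variables $\sum_{k\le L}\varphi_r(Y_k)$ converge in probability to $\int\varphi\,dN_i$.
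\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PoissonGauss}]
Let $(F_p)$ be a dense sequence in $L^2(\mu^*)$. We choose integers $1=r_0<r_1<\cdots$ by induction, and put
\[
\mathcal C_p=\mathcal G_{r_0,r_1}\vee\dots\vee\mathcal G_{r_{p-1},r_p},
\]
with $\mathcal C_0$ trivial. By Lemma \ref{lem:complement}, $L^2(\mu^*)=L^2(\mathcal C_p)\otimes L^2(\mathcal F_{r_p})$. By Lemma \ref{lem:exhaust}, the conditional expectations on $\mathcal C_p\vee\mathcal G_{r_p,r}$ converge strongly to the identity as $r\to\infty$. We can therefore choose $r_{p+1}$ so that $F_1,\dots,F_{p+1}$ are within $2^{-p}$ of $L^2(\mathcal C_{p+1})$.

The independent factors $\mathcal G_{r_p,r_{p+1}}$ then generate $\mathcal A^*$, and so
\begin{equation}\label{eq:product}
T_*\simeq\prod_{j\ge1}S_j^{\times\infty}.
\end{equation}
The right side is already a Gaussian system.

To see that it is isomorphic to a standard one, we use Proposition \ref{prop:multiplicity} of the Appendix: $S_j\times S_{j+1}\simeq S_j^{\times\infty}\times S_{j+1}$. Start from $\prod_jS_j$ and apply this for all odd $j$. Then apply it for all even $j$, each time with one of the copies of $S_{j+1}$. We obtain $\prod_jS_j\simeq\prod_jS_j^{\times\infty}$. By Proposition \ref{prop:properties}, $\prod_jS_j\simeq G_\sigma$, and this system is weakly mixing and rigid.
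\end{proof}

\begin{rem}
By \eqref{eq:product}, $T_*\simeq T_*\times T_*$. The latter is the suspension over two disjoint copies of $X$. So a Poisson suspension of zero entropy need not determine its base, nor even whether the base is ergodic.
\end{rem}

\begin{rem}
Parreau and Roy proved that, over an ergodic base and under property CP, each non-trivial factor contains a non-trivial Poissonian factor \cite[Theorem 2]{PR}. Our example shows that singular spectrum cannot replace property CP. The factor $\mathcal G_{1,2}$ is independent of $N(C_r)$ for $r\ge2$. If $0<\mu(D)<\infty$, the covariance $\mu(D\cap C_r)$ of $N(D)$ and $N(C_r)$ is positive for large $r$. So no such $N(D)$ is $\mathcal G_{1,2}$-measurable.
\end{rem}

\section{Appendix}

We use three standard facts about a von Neumann algebra $\mathcal M$ and a non-zero projection $p\in\mathcal M$ (see \cite[Chapter V]{Ta}).
\begin{itemize}
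\item If $p$ is properly infinite, there are $v_1,v_2,\dots$ in $\mathcal M$ with $v_k^*v_k=p$ and $\sum_kv_kv_k^*=p$.
\item Otherwise, $\mathcal M$ has a normal semifinite trace with $0<\tr(p)<\infty$.
\item A normal trace is lower semicontinuous for the strong topology on bounded sets of positive operators.
\end{itemize}

\begin{prop}\label{prop:multiplicity}
For $j<i$, the systems $S_j\times S_i$ and $S_j^{\times\infty}\times S_i$ are isomorphic.
\end{prop}

\begin{proof}
Write $U=U_j$ and $S=S_i$. Let $\mathcal M$ consist of the bounded measurable families $A(\omega)$, $\omega\in\Omega_i$, of operators on $H_j^\C$ such that $UA(S\omega)=A(\omega)U$ almost surely. It is a von Neumann algebra on $L^2(\Omega_i;H_j^\C)$, namely the commutant of $L^\infty(\gamma_i)$ and of the unitary operator $F\mapsto U(F\circ S)$.

The algebra $\mathcal M$ contains $U$ and its spectral projections $p(D)$, $D\subset\T$. For $\xi\in L^\infty(\gamma_i)$, it also contains the operator $R_\xi$ of multiplication by $(\omega,z)\mapsto\xi(S_{i,z}\omega)$, and $U^{-1}R_\xi U=R_{\xi\circ S}$.

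Fix $t\in\T$. By Rokhlin's lemma there are functions $\xi_n$ of modulus one such that $(\xi_n\circ S)/\xi_n\to e(t)$ in measure. Then
\begin{equation}\label{eq:rotate}
R_{\xi_n}UR_{\xi_n}^*=U\,R_{(\xi_n\circ S)/\xi_n}\longrightarrow e(t)\,U\quad\text{strongly}.
\end{equation}

We claim that $p=p\big((0,\frac12)\big)$ is properly infinite. If not, take a normal trace with $0<\tr(p)<\infty$, and let $\kappa(D)=\tr p(D)$. This is a non-zero Borel measure which vanishes on $\sigma_j$-null sets. By \eqref{eq:rotate}, unitary invariance of the trace and lower semicontinuity,
\[
\int g(x+t)\,d\kappa(x)\le\int g\,d\kappa
\]
for every continuous $g\ge0$ and every $t$. Taking $g$ supported in $(0,\frac12)$ shows that $\kappa$ is finite. The inequality then shows that $\kappa$ is invariant under rotations. This is impossible, since $\sigma_j$ is singular, and the claim follows.

Take $v_k$ as above and let $H^+=pH_j^\C$. For almost every $\omega$, the map
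\[
O(\omega):(h_k)_{k\ge1}\longmapsto\sum_kv_k(\omega)h_k
\]
is an isometry of $(H^+)^{\oplus\infty}$ onto $H^+$, and $UO(S\omega)=O(\omega)U^{\oplus\infty}$. Since $\sigma_j$ is continuous, $H_j^\C$ is the orthogonal sum of $H^+$ and its complex conjugate. So $h\mapsto\sqrt2\,ph$ is a real linear isometry of $H_j$ onto $H^+$, and it commutes with $U$. Through this identification Lemma \ref{lem:change} applies, with $V=U^{\oplus\infty}$.
\end{proof}

\end{document}
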